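\documentclass[10pt]{amsart}
\usepackage{amssymb,amsmath,amsthm,esint}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{prop}{Proposition}[section]
\newtheorem{lemma}{Lemma}[section]
\newtheorem{claim}{Claim}[section]
\newtheorem{remark}{Remark}[section]
\newtheorem{question}{Question}
\numberwithin{equation}{section}
\newcommand{\ddb}{\sqrt{-1}\partial\overline\partial}
\newcommand{\Ric}{\operatorname{Ric}}
\newcommand{\Rm}{\operatorname{Rm}}
\newcommand{\tr}{\operatorname{tr}}
\newcommand{\vol}{\operatorname{vol}}
\newcommand{\diam}{\operatorname{diam}}
\newcommand{\Hom}{\operatorname{Hom}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\fn}{\mathfrak{n}}
\newcommand{\fz}{\mathfrak{z}}
\newcommand{\fs}{\mathfrak{s}}
\newcommand{\fh}{\mathfrak{h}}
\newcommand{\fv}{\mathfrak{v}}
\newcommand{\fu}{\mathfrak{u}}

\title[Finiteness without a volume bound]{On the finiteness of K\"ahler manifolds with bisectional curvature lower bound}
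\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\begin{abstract}
Let $M^n$ be a compact K\"ahler manifold with bisectional curvature at least $-1$ and diameter at most $D$. We prove that $M$ belongs to one of finitely many diffeomorphism types, unless it is smoothly fibered by Fano manifolds covered by small rational curves. No lower bound on the volume is assumed. The analytic step is a uniform curvature estimate for the K\"ahler--Ricci flow starting from collapsed metrics.
\end{abstract}
\maketitle

\section{\bf Introduction}

A K\"ahler manifold is said to satisfy $BK\geq -\kappa$ if
$$R(X,\overline X,Y,\overline Y)\geq-\kappa\big(|X|^2|Y|^2+|\langle X,\overline Y\rangle|^2\big)$$
for all $(1,0)$ vectors $X,Y$. This paper concerns the following question. All manifolds are connected.

\begin{question}\label{q}
Do the compact K\"ahler $n$-folds with $BK\geq-1$ and $\diam\leq D$ fall into finitely many diffeomorphism types?
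\end{question}

The Riemannian analogue is false. The finiteness theorems of Cheeger \cite{Ch}, Grove--Petersen--Wu \cite{GPW} and Perelman \cite{Ka} need a lower volume bound, as lens spaces and nilmanifolds show. Without it one has only weaker conclusions, such as Gromov's bound on the Betti numbers \cite{Gr}.

The K\"ahler theory was developed by G. Liu. In \cite{L2} he proved Yau's uniformization conjecture for manifolds of maximal volume growth, together with a stability theorem for noncollapsed sequences with $BK\geq-1$. The latter gives finitely many homeomorphism types once $\vol\geq v>0$. Bamler--Cabezas-Rivas--Wilking \cite{BCW} and Lee--Tam \cite{LT} smoothed such manifolds by the Ricci flow, which gives finitely many diffeomorphism types and shows that the limits are complex manifolds. A proof of Yau's conjecture with no volume hypothesis has now appeared \cite{OA}, but the theory of the bound $BK\geq-1$ has continued to rest on noncollapsing. The closest result without it that we know is due to Fang--Rong \cite{FR}. It treats symplectic manifolds with finite fundamental group and two-sided sectional curvature bounds; see also \cite{RY}. To our knowledge, not even a bound on all Betti numbers was known for the non-uniruled manifolds in question \ref{q}.

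We answer the question outside one explicit class of fibrations.

\begin{theorem}\label{thm1}
Given $n$ and $D$, there is a finite list of closed smooth manifolds such that every compact K\"ahler manifold $M^n$ with $BK\geq-1$ and $\diam M\leq D$ satisfies at least one of the following.
\begin{itemize}
\item[(a)] $M$ is diffeomorphic to a manifold in the list.
\item[(b)] There is a holomorphic submersion $M\to Y$ with $0<\dim Y<n$, whose fibers are Fano manifolds covered by rational curves of area less than $\pi$.
\end{itemize}
In particular, question \ref{q} has a positive answer among non-uniruled manifolds.
\end{theorem}

Fibrations are also covered when the average of the scalar curvature $S$ is bounded above. This average depends only on $c_1(M)$ and the K\"ahler class.

\begin{theorem}\label{thm2}
Consider the compact K\"ahler $n$-folds with $BK\geq-1$, $\diam\leq D$ and $\fint_MS\leq\Lambda$.
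\begin{enumerate}
\item They fall into finitely many diffeomorphism types.
\item If $\pi_1(M)$ has no infinite abelian normal subgroup, then $\vol M\geq v(n,D,\Lambda)>0$.
\item Every Gromov--Hausdorff limit of them is bi-H\"older homeomorphic to $Q/SO(2n)$, where $Q$ is a closed Riemannian manifold and the action is isometric with virtually abelian isotropy groups.
\end{enumerate}
\end{theorem}

\begin{remark}
The class with $BK\geq-1$, $\diam\leq D$, $\vol\geq v$ satisfies these hypotheses. Indeed, by \cite{BCW} its K\"ahler--Ricci flows exist for a uniform time $\tau$, which forces $\fint_MS\leq n/\tau$. So does the class with $|\sec|\leq1$ and $\diam\leq D$, after scaling, and (1) seems to be new even there. Part (2) says that for simply connected manifolds in theorem \ref{thm2}, the noncollapsing assumed in \cite{L2} is automatic.
\end{remark}

The analytic basis of both theorems is a smoothing result that allows collapse.

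\begin{theorem}\label{thm3}
Given $n$ and $\Lambda$, there are $\tau,A,L>0$ with the following property. Let $(M^n,g_0)$ be compact K\"ahler with $BK\geq-1$ and $\fint_{B(x,1)}S\leq\Lambda$ for all $x$. Then the K\"ahler--Ricci flow from $g_0$ exists on $[0,\tau]$ and satisfies $|\Rm|\leq A/t$ and $BK\geq-L$.
\end{theorem}

\begin{remark}
A small round $\mathbb P^1$ shows that theorem \ref{thm3} needs the bound $\Lambda$. We do not know whether alternative (b) can be removed from theorem \ref{thm1} when $n\geq3$. For $n=2$ it can. In that case $M$ is a $\mathbb P^1$-bundle over a curve, whose genus is bounded by the Gromov--Gallot estimate for $b_1$.
\end{remark}

Here is the strategy. As in \cite{MSY,NT}, we write the Ricci form as a bounded form plus $\ddb u$. A version of Liu's three circle theorem \cite{L1} shows that if $|\Rm|\leq A/t$ along the flow, then $u$ oscillates by only $O(\log A)$ on parabolic balls. This improves the curvature bound to $O(\log^2A)/t$. The step is modeled on Perelman's estimate for the Ricci potential \cite{ST} and on the heat kernel methods of \cite{HN,Ba}. For the lower curvature bound we follow the $L^1$ method of \cite{BCW}, with the potential $u$ replacing noncollapsing. After smoothing, the collapse takes place along nilmanifolds \cite{CFG}. We use Hodge theory with local coefficients to show that these are tori, with finitely many possible monodromies and Euler classes. The untwisted prototypes of this argument are in \cite{Bl,BG}.

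Section 2 collects the results we quote. Theorem \ref{thm3} is proved in section 3. Section 4 treats collapse with bounded curvature. Theorems \ref{thm2} and \ref{thm1} are proved in sections 5 and 6.

\section{\bf Preliminaries}

We write $\omega=\sqrt{-1}g_{j\bar k}dz^j\wedge d\bar z^k$, $\Delta=g^{j\bar k}\partial_j\partial_{\bar k}$ and $S=g^{j\bar k}R_{j\bar k}$. Thus $\Delta$ and $S$ are half of their Riemannian counterparts. The K\"ahler--Ricci flow is $\partial_t\omega=-\Ric$.

Let $\ell(x)\geq0$ be the least number with $R(X,\overline X,Y,\overline Y)\geq-\ell(x)$ for all unit $X,Y$ at $x$. Then $BK\geq-\ell$, and $BK\geq-1$ implies $\ell\leq2$. Expanding $S$ in two unitary frames, one containing $X$ and the other $Y$, gives
\begin{equation}\label{alg}
\begin{gathered}
\Ric\geq-n\ell\,\omega,\qquad|\Rm|\leq C(n)(S_++\ell),\\
\Ric(X,\overline X)+\Ric(Y,\overline Y)\leq S+R(X,\overline X,Y,\overline Y)+(n-1)^2\ell.
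\end{gathered}
\end{equation}

We use volume comparison, the Gaussian heat kernel bound \cite{LY}, and the elliptic and parabolic mean value inequalities that follow from the local Sobolev inequality of \cite{SC}. Stated with averaged integrals, these need a lower Ricci bound but no volume bound.

The structure of collapse with bounded curvature is given in \cite{Fu} and \cite[\S\S2--4]{CFG}.

\begin{prop}\label{cfg}
Let $M_i$ be closed oriented Riemannian $m$-manifolds with $\diam\leq D$ and $|\nabla^k\Rm|\leq C_k$ for all $k$. Let $P_i$ be the oriented orthonormal frame bundle and $G=SO(m)$. Along a subsequence, $P_i$ converges equivariantly to a closed Riemannian $G$-manifold $Q$. There are $\delta_i\to0$ and $G$-equivariant fiber bundles $\pi_i:P_i\to Q$ with the following properties.
\begin{enumerate}
\item $\pi_i$ is a $\delta_i$-almost Riemannian submersion whose fibers have intrinsic diameter at most $\delta_i$.
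\item The fibers are nilmanifolds $\Gamma_i\backslash N_i$, with $N_i$ simply connected. The structure group and $G$ act on them by affine maps. Over a ball $U\subset Q$, the group $N_i$ thus acts on the universal cover $U\times N_i$ of $\pi_i^{-1}(U)$. The generating vector fields form a local system $\fn_i$ of Lie algebras on $P_i$, which descends to $M_i$.
\item After a $G$-invariant change of the metric on $P_i$ that tends to $0$ in every $C^k$, the flat sections $v$ of $\fn_i$ are Killing fields, and $|\nabla^kv|\leq C_k'|v|$ pointwise.
\end{enumerate}
\end{prop}

A local system is \emph{semisimple} if it is a direct sum of irreducible ones.

\begin{prop}[\cite{Co,Si}]\label{hodge}
Let $E$ be a semisimple real local system on a compact K\"ahler manifold $M^n$.
\begin{enumerate}
\item $E$ has an energy minimizing metric $H$. In a flat frame, $\Psi=H^{-1}dH$ is divergence free, and $\tr(\Psi^{1,0}\otimes\Psi^{1,0})$ is a holomorphic symmetric differential.
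\item Multiplication by $[\omega]^{n-1}$ is an isomorphism $H^1(M;E)\to H^{2n-1}(M;E)$.
\end{enumerate}
\end{prop}

The K\"ahler version of Mori's cone theorem is \cite[Theorem 0.5]{HP}, whose hypothesis was verified in \cite[Theorem 1.1]{Ou}. It is used only in section 6.

\begin{prop}\label{cone}
Let $M^n$ be a compact K\"ahler manifold. The closed cone of classes of positive closed currents of bidimension $(1,1)$ is generated by its $K_M$-nonnegative part and by rational curves $C_j$ with $0<-K_M\cdot C_j\leq2n$.
\end{prop}

Finally, let $\Pi$ be a group with a fixed finite symmetric generating set. Call an inner product on a representation of $\Pi$ \emph{$C$-bounded} if every generator has operator norm at most $C$. Part (1) below is the argument of Deligne \cite{De}.

\begin{lemma}\label{rep}
(1) Up to isomorphism, only finitely many $\Pi$-lattices of a given rank are semisimple over $\mathbb Q$ and have a $C$-bounded inner product.

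(2) Let $E$ be a fixed semisimple real representation. For any $C$-bounded inner product, each invariant subspace is the image of an invariant projection of norm at most $C'=C'(E,C)$. If $E$ is irreducible, any two $C$-bounded inner products are $C'$-equivalent after scaling.
\end{lemma}

\begin{proof}
(1) A semisimple representation of given rank is determined by the traces of finitely many words, and these are bounded integers. Each of the resulting rational representations contains finitely many isomorphism classes of lattices, by the Jordan--Zassenhaus theorem.

(2) The image of $\Pi$ spans a product of matrix algebras over $\mathbb R,\mathbb C,\mathbb H$. This algebra is also spanned by the product $\mathcal K$ of the corresponding unitary groups. Since finitely many words span it, $\mathcal K$ is uniformly bounded for all $C$-bounded inner products. By averaging, each of them is uniformly equivalent to a $\mathcal K$-invariant one. Both assertions are clear for $\mathcal K$-invariant inner products.
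\end{proof}

\section{\bf Smoothing without a volume bound}

We begin with a variant of the three circle theorem of \cite{L1}. Throughout this section $M$ is compact K\"ahler.

\begin{lemma}\label{three}
Let $f$ be smooth, with $\ell\leq(4\rho)^{-2}$ and $\ddb f\geq-(4\rho)^{-2}\omega$. Put $m(r)=\max_{\overline{B}(x,r)}f$. If $m(\rho)-m(\rho')\leq a\log(\rho/\rho')$ for some $\rho'\leq\rho/2$ and $a\geq1$, then
$$m(r)-m(r')\leq2a\log(r/r')\qquad\text{for }0<r'<r\leq\rho'.$$
\end{lemma}

\begin{proof}
Scale so that $\rho=\frac14$. Let $d=d(x,\cdot)$, $e=(\nabla d-\sqrt{-1}J\nabla d)/\sqrt2$ and $\phi(r)=\log r-r$. The index form, tested on multiples of $J\nabla d$, gives $\nabla^2d(J\nabla d,J\nabla d)\leq d^{-1}+d$ in the barrier sense. Therefore
$$\phi(d)_{e\bar e}\leq\tfrac12(1-d-d^{-1})<-1\qquad\text{for }0<d\leq\tfrac14.$$
So $f-2a\phi(d)$ has no local maximum in this range. It follows that $b(r)=m(r)-2a\phi(r)$ satisfies $b(r)\leq\max(b(r'),b(\rho))$ whenever $r'<r<\rho$.

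Since $\phi(\rho)-\phi(\rho')>\frac12\log(\rho/\rho')$, we have $b(\rho')>b(\rho)$. Taking $r=\rho'$ gives $b(r')>b(\rho)$ for every $r'<\rho'$. Hence $b$ is nonincreasing on $(0,\rho']$.
\end{proof}

\begin{lemma}\label{pot}
Under the hypotheses of theorem \ref{thm3}, we can write $\Ric(g_0)=\eta_0+\ddb u_0$ with $u_0\leq0$ and $|\eta_0|\leq a$, where $a=a(n,\Lambda)\geq1$. Moreover, $m_0(x,r)=\max_{\overline B(x,r)}u_0$ satisfies
\begin{equation}\label{m0}
\begin{aligned}
m_0(x,r)-m_0(x,r')&\leq a(1+\log(r/r'))&&(0<r'<r),\\
m_0(x,r)&\geq-a(1+\log(1/r))&&(r\leq1).
\end{aligned}
\end{equation}
\end{lemma}

\begin{proof}
For the fixed metric $g_0$ put $\eta(s)=\Ric+\ddb\int_0^se^{\sigma\Delta}S\,d\sigma$. Then $\tr\eta=e^{s\Delta}S$ and $\partial_s\eta=\ddb\tr\eta$. As $\eta$ is closed, this is the heat equation
\begin{equation}\label{lich}
\partial_s\eta_{j\bar k}=\Delta\eta_{j\bar k}+R_{j\bar kp\bar q}\eta_{q\bar p}-\tfrac12(R_{j\bar p}\eta_{p\bar k}+\eta_{j\bar p}R_{p\bar k}).
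\end{equation}
In a frame diagonalizing $\eta$, the curvature terms paired with $\eta$ give $-\frac12\sum R_{j\bar jk\bar k}(\eta_j-\eta_k)^2\leq C|\eta|^2$. Thus $|\eta(1)|\leq Ce^{\Delta}|\Ric|\leq Ce^\Delta(S+C)$.

The Gaussian bound and volume comparison give $e^\Delta(S+C)\leq C(n,\Lambda)$. They also give $\fint_{B(x,1)}e^{s\Delta}(S+C)\leq C(n,\Lambda)$ for $s\leq1$. Set $\eta_0=\eta(1)$ and $u_0=-\int_0^1e^{s\Delta}(S+2n^2)\,ds$. Then $u_0\leq0$, $\ddb u_0\geq-C\omega$ and $\fint_{B(x,1)}u_0\geq-C$. By volume comparison, $m_0(x,\rho')\geq-C(n,\Lambda,\rho')$ for each $\rho'\leq1$. Lemma \ref{three}, with $\rho=2\rho'$ small in terms of $n$ and $\Lambda$, now gives (\ref{m0}).
\end{proof}

The first inequality of the next lemma is a variant of one in \cite{BCW}. We include the proof because the coefficient of $S$ must be exactly $1$.

\begin{lemma}\label{evol}
Along the K\"ahler--Ricci flow, in the barrier sense,
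$$(\partial_t-\Delta)\ell\leq(S+C(n)\ell)\ell,\qquad(\partial_t-\Delta)|\eta|\leq(S+C(n)\ell)|\eta|.$$
Here $\eta$ is any closed real $(1,1)$-form with $\partial_t\eta=\ddb\tr\eta$.
\end{lemma}

\begin{proof}
Suppose that $R(X,\overline X,Y,\overline Y)=-\ell<0$ at a point, with $X,Y$ unit. In an evolving unitary frame \cite{Mok},
$$(\partial_t-\Delta)R_{X\bar XY\bar Y}=\sum_{p,q}\big(R_{X\bar Xp\bar q}R_{q\bar pY\bar Y}-|R_{p\bar Xq\bar Y}|^2+|R_{X\bar Yp\bar q}|^2\big).$$
Let $F_{j\bar kp\bar q}=R_{j\bar kp\bar q}+\ell g_{j\bar k}g_{p\bar q}$. Following Mok, vary the null pair to $(X+sU,Y+\bar sV)$. The coefficient of $|s|^2$ gives
$$F_{U\bar UY\bar Y}+F_{X\bar XV\bar V}+2\operatorname{Re}F_{U\bar XV\bar Y}\geq0.$$
Write this form as $\sum_k|\alpha_k(U)+\overline{\beta_k(V)}|^2$ with $\alpha_k,\beta_k$ linear, and put $c_{kl}=\sum_p\alpha_{kp}\overline{\beta_{lp}}$. Then
$$\sum F_{X\bar Xp\bar q}F_{q\bar pY\bar Y}=\sum|c_{kl}|^2\geq\sum c_{kl}\overline{c_{lk}}=\sum F_{p\bar Xq\bar Y}\overline{F_{q\bar Xp\bar Y}}\geq\sum|R_{p\bar Xq\bar Y}|^2-2\ell^2.$$
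The left side equals $\sum R_{X\bar Xp\bar q}R_{q\bar pY\bar Y}+\ell(R_{X\bar X}+R_{Y\bar Y})+n\ell^2$. The first inequality of the lemma follows from (\ref{alg}).

The form $\eta$ satisfies (\ref{lich}). In the evolution of $|\eta|^2$, the Ricci terms cancel against the derivative of the metric. The remaining curvature term is $2\sum R_{j\bar jk\bar k}\eta_j\eta_k$, and
$$\sum R_{j\bar jk\bar k}\eta_j\eta_k\leq\sum(R_{j\bar jk\bar k}+\ell)\eta_j\eta_k\leq\sum(R_{j\bar jk\bar k}+\ell)\eta_j^2\leq(S+n^2\ell)|\eta|^2.$$
Kato's inequality finishes the proof.
\end{proof}

\begin{proof}[Proof of theorem \ref{thm3}]
Along the flow solve
$$(\partial_t-\Delta)u=0,\quad u(0)=u_0;\qquad(\partial_t-\Delta)w=Sw,\quad w(0)=1.$$
Put $\eta=\Ric-\ddb u$. Then $\partial_t\eta=\ddb\tr\eta$ and $\partial_tu=S-\tr\eta$.

We shall choose $A\geq1$, then $W\geq2$, then $\tau$, all in terms of $n$ and $\Lambda$. Suppose that for some $T\leq\tau$,
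\begin{equation}\label{boot}
t(|\Rm|+|\partial u|^2)\leq A,\qquad w\leq W\qquad\text{on }M\times[0,T].
\end{equation}
This holds for small $T$. We will show that (\ref{boot}) implies the same bounds with $A/2$ and $W/2$. Since the flow continues while its curvature is bounded, (\ref{boot}) then holds with $T=\tau$.

Put $L=4aW$. As long as $\ell\leq L$, lemma \ref{evol} and the maximum principle give $\ell\leq2e^{CLt}w$ and $|\eta|\leq ae^{CLt}w$. We take $L\tau$ small. Then on $[0,T]$,
\begin{equation}\label{basic}
\ell\leq L,\qquad|\eta|\leq L,\qquad d_t\leq2d_0,\qquad u_0-1\leq u\leq0.
\end{equation}
In particular $BK\geq-L$. By (\ref{alg}) and \cite[Lemma 8.3]{P},
\begin{equation}\label{dist}
-C(n)\sqrt{A/s}\leq\partial_sd_s\leq nL\,d_s.
\end{equation}
Fix $(x,t)$ with $0<t\leq T$. By (\ref{dist}) and Laplacian comparison, for a suitable $C(n)$ the function
$$\psi(y,s)=\sqrt{d_s(x,y)^2+t}+C(n)\sqrt{As}$$
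satisfies $(\partial_s-\Delta)\psi\geq0$ weakly on $M\times(0,t]$.

\begin{claim}\label{osc}
For $0<s\leq T$ and all $y,z$,
$$|u(y,s)-u(z,s)|\leq C(n)\,a\log\big(e+d_s(y,z)\sqrt{A/s}\big).$$
\end{claim}

\begin{proof}
Let $m_s(r)$ be the maximum of $u(s)$ on $\overline B_s(y,r)$. By (\ref{m0}) and (\ref{basic}),
\begin{equation}\label{ms}
-a(2+\log(2/r))\leq m_s(r)\leq0\qquad(r\leq1).
\end{equation}
We have $\ddb u\geq-(n+1)L\omega$. Put $\rho=(16(n+1)L)^{-1/2}\leq\frac14$. By (\ref{ms}), $m_s(\rho)-m_s(\rho^2)\leq4a\log(1/\rho)$. Lemma \ref{three} with $\rho'=\rho^2$ gives
$$m_s(r)-m_s(r')\leq8a\log(r/r')\qquad\text{for }r'<r\leq\rho^2.$$
The point is that the constant $8a$ does not depend on $A$ or $L$.

Require $\tau\leq\rho^8$, so that $r_*=\sqrt{s/A}\leq\rho^4$. The gradient bound in (\ref{boot}) gives $m_s(r_*)\leq u(y,s)+2$. Let $d=d_s(y,z)$. If $d\leq\rho^2$, then $u(z,s)\leq m_s(r_*)+8a\log_+(d/r_*)$. If $d>\rho^2$, use $u(z,s)\leq0$, (\ref{ms}) and $1/r_*\leq(d/r_*)^2$. In both cases $u(z,s)-u(y,s)$ has the required upper bound. Now exchange $y$ and $z$.
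\end{proof}

\begin{claim}
At $(x,t)$ we have $t(|\Rm|+|\partial u|^2)\leq C(n)a^2\log^2(e+A)$.
\end{claim}

\begin{proof}
Let $\nu_s$, $s\leq t$, be the conjugate heat kernel measures based at $(x,t)$. They are probability measures with $\frac d{ds}\int f\,d\nu_s=\int(\partial_s-\Delta)f\,d\nu_s$. Taking $f=\psi$ gives $\int d_s(x,\cdot)\,d\nu_s\leq C(n)\sqrt{At}$. The function $\log^2(e+r)$ is concave for $r\geq0$. Hence claim \ref{osc} and Jensen's inequality give
$$V:=\int\big(u(\cdot,t/2)-u(x,t/2)\big)^2d\nu_{t/2}\leq C(n)a^2\log^2(e+A).$$
For any constant $c$,
\begin{gather*}
(\partial_s-\Delta)(u-c)^2=-2|\partial u|^2,\qquad(\partial_s-\Delta)|\partial u|^2\leq-|\partial\overline\partial u|^2,\\
(\partial_s-\Delta)S=|\Ric|^2.
\end{gather*}
The first two relations show that $\int|\partial u|^2d\nu_s$ is nonincreasing and is at most $2V/t$ at $s=3t/4$. So $|\partial u|^2(x,t)\leq2V/t$. Since $|\Ric|^2\leq2|\partial\overline\partial u|^2+2L^2$ and $Lt\leq1$, they also give
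$$\int_{3t/4}^t\int|\Ric|^2d\nu_s\,ds\leq\frac{4V+1}t.$$
Choose $s\in[3t/4,t]$ with $\int|\Ric|^2d\nu_s\leq4(4V+1)/t^2$. Integrating the third relation from $s$ to $t$ gives $S(x,t)\leq C(n)(V+1)/t$. By (\ref{alg}), $|\Rm|$ obeys the same bound.
\end{proof}

Now fix $A=A(n,\Lambda)$ so large that $C(n)a^2\log^2(e+A)\leq A/2$. In the next claim, constants depend on $n,\Lambda,A$ but not on $W$.

\begin{claim}
$w(x,t)\leq C$.
\end{claim}

\begin{proof}
Let $B=B_t(x,\sqrt t)$ and $v_0=\vol_0B_0(x,\sqrt t)$. On $[t/2,t]$ the curvature is at most $2A/t$, and the metrics are uniformly equivalent. The parabolic mean value inequality gives
$$w(x,t)\leq C\sup_{t/2\leq s\leq t}\ \frac1{\vol_sB}\int_Bw\,dV_s.$$
It suffices to prove that $\int_Bw\,dV_s\leq Cv_0$ and $\vol_sB\geq cv_0$.

Write $w(z,s)=\int\mathcal G(z,s;y)\,dV_0(y)$, where $\mathcal G$ is the fundamental solution of $\partial_s-\Delta-S$. Since $\partial_sdV=-S\,dV$, we have $\frac d{ds}\int\mathcal G\varphi\,dV_s=\int\mathcal G(\partial_s+\Delta)\varphi\,dV_s$. Take
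$$\varphi(z,s)=\exp\Big(e^{-nLs}\sqrt{1+d_s(y,z)^2/t}\Big).$$
By (\ref{dist}) and Laplacian comparison, $(\partial_s+\Delta)\varphi\leq C\varphi/t$. Hence $\int\mathcal G\,e^{d_s(y,z)/2\sqrt t}\,dV_s(z)\leq C$. For $z\in B$, (\ref{dist}) gives $d_s(y,z)\geq d_0(x,y)-C\sqrt t$. Therefore, by volume comparison for $g_0$,
$$\int_Bw\,dV_s\leq C\int_Me^{-d_0(x,y)/2\sqrt t}\,dV_0(y)\leq Cv_0.$$

Next let $m=m_0(x,\sqrt t)$ and $B'=B_0(x,\sqrt t/2)\subset B$. By (\ref{m0}), the inequality $u\leq m+2a\psi/\sqrt t$ holds at time $0$, and hence up to time $t$. Thus $u\leq m+C$ on $B'\times[0,t]$. Since $\partial_su=S-\tr\eta$, we have $dV_s\geq e^{u_0-u-1}dV_0$. Also $\Delta_0e^{u_0}\geq-Ce^{u_0}$. The elliptic mean value inequality and (\ref{m0}) give
$$\vol_sB\geq ce^{-m}\int_{B'}e^{u_0}dV_0\geq c\,e^{m_0(x,\sqrt t/4)-m}\,v_0\geq cv_0.\qedhere$$
\end{proof}

Take $W=2\max(C,1)$, and then choose $\tau$ as required above. Both bounds in (\ref{boot}) are improved by a factor of two, and the theorem follows.
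\end{proof}

\section{\bf Collapsing K\"ahler manifolds with bounded curvature}

\begin{prop}\label{bdd}
Let $M_i$ be compact K\"ahler $n$-folds with $\diam\leq D$ and $|\nabla^k\Rm|\leq C_k$ for all $k$. Then a subsequence consists of mutually diffeomorphic manifolds. If $\vol M_i\to0$, then along a subsequence $\pi_1(M_i)$ has an infinite abelian normal subgroup.
\end{prop}

The proof occupies this section. Apply proposition \ref{cfg} with $G=SO(2n)$. We drop the index $i$ and pass to subsequences freely. The words \emph{fixed} and \emph{bounded} mean independently of $i$. Put $\Pi=\pi_1(Q,q_0)$.

The center $\fz$ of $\fn$ is a $G$-equivariant local system on $Q$, with lattice $\fz_\Z=\fz\cap\log\Gamma$. As $G$ is connected, its subsystems and the maps between them are automatically equivariant. They define local systems on $M$ with the same monodromy groups.

A central field has constant length along each fiber. This defines a metric $h$ on $\fz$ whose derivatives are bounded relative to $h$, by proposition \ref{cfg}(3). At every point, the generators of $\Pi$ are represented by loops of bounded length in $P$, so $h$ is $C$-bounded.

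We record two more consequences of proposition \ref{cfg}.

\medskip\noindent\emph{Almost invariance.} Let $\sigma$ be a tensor on $\pi^{-1}(U)$, bounded in every $C^k$, and lift it to $U\times N$. Given $b\in N$ and a point $p$, some $\gamma b$ with $\gamma\in\Gamma$ moves $p$ by at most $\delta$ along the fiber. By proposition \ref{cfg}(3), $\gamma b$ is $O(\delta)$-close to the identity near $p$ in every $C^k$. Since $b^*\sigma=(\gamma b)^*\sigma$, we get $b^*\sigma-\sigma\to0$ in every $C^k$, uniformly in $b$.

By a \emph{local limit} we mean a smooth limit of the data pulled back to balls of a fixed small radius in $T_{x_i}M_i$, for arbitrary $x_i\in M_i$. In a local limit the fields of $\fz$ preserve all limit tensors, so they are commuting holomorphic Killing fields. On the frame bundle they preserve the soldering form. Hence a field of unit $h$-length does not vanish identically on the limit ball.

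\medskip\noindent\emph{Isotropy.} Let $\fz_x$ be the space of central fields vanishing at $x\in M$. Let $p\in P$ lie over $x$, and let $q=\pi(p)$. The identity component $G_q^0$ of the isotropy group acts freely and affinely on the fiber over $q$. Being compact and connected, it acts by central translations. Conversely, each $v\in\fz_x$ is tangent at $p$ to the $G$-orbit, and so comes from $G_q^0$. Thus $G_q^0\cong\fz_x/(\fz_x\cap\fz_\Z)$, with uniformly equivalent norms. There are finitely many isotropy types on $Q$. Therefore
\begin{equation}\label{iso}
\fz_x\cap\fz_\Z\ \text{ has a basis in which $h$ is uniformly equivalent to the standard norm.}
\end{equation}

Let $\fs\subset\fz$ be the sum of all irreducible rational subsystems. It is semisimple. By lemma \ref{rep}, we may assume that $\fs_\Z=\fs\cap\fz_\Z$ is isomorphic to a fixed $\Pi$-lattice.

The torus $T=\fs/\fs_\Z$ acts on the covering $\widetilde M$ defined by the monodromy of $\fs$, and the deck group normalizes it. We can therefore average over $T$ the forms on $M$ with coefficients in local systems that are trivial on $\widetilde M$. Averaging preserves cohomology classes. Indeed, the inclusion of invariant forms is a quasi-isomorphism on each tube around an orbit, where only finitely many deck transformations intervene, and hence on $M$ by Mayer--Vietoris. Averaging is a left inverse of this inclusion.

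Let $\hat\omega$ be the average of $\omega$. By almost invariance, $\hat\omega-\omega\to0$ in every $C^k$, so $\hat\omega$ is symplectic. The rule $v\mapsto\iota_v\hat\omega$ defines a closed $1$-form $\kappa$ with values in $\fs^*$.

Let $\fh$ be the sum of the irreducible rational subsystems $V\subset\fs$ for which $\kappa|_V$ is exact. It is a direct sum of some of them, so $\kappa|_\fh=d\mu$ for a section $\mu$ of $\fh^*$. Choose a rational complement, $\fs=\fh\oplus\fv$. We may assume that $\fh_\Z$ and $\fu_\Z=\fs_\Z/\fh_\Z$ are also isomorphic to fixed lattices.

\begin{claim}\label{split}
There is a class $\alpha\in H^1(M;\fv)$ whose restriction to the fibers of $\pi$ defines a flat Lie algebra homomorphism $\lambda:\fn\to\fv$ with $\lambda|_\fv=\mathrm{id}$.
\end{claim}

\begin{proof}
Represent $\alpha\in H^1(M;\fv)$ by an invariant closed form. Then $v\mapsto\alpha(v)$ is a flat map $\iota\alpha:\fs\to\fv$. It is given by periods over orbits, so it is rational when $\alpha$ is.

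Let $V\subset\fv$ be rational and irreducible. Then $[\kappa|_V]\neq0$. By proposition \ref{hodge}(2) and Poincar\'e duality, some rational $\alpha\in H^1(M;V)$ satisfies $\int\langle\alpha\wedge\kappa\rangle\wedge\hat\omega^{n-1}\neq0$. Contract the identity $\alpha\wedge\hat\omega^n=0$ with $v\in V$ and take the trace. This gives
$$\tr(\iota\alpha|_V)\int_M\hat\omega^n=n\int_M\langle\alpha\wedge\kappa\rangle\wedge\hat\omega^{n-1}\neq0.$$
The maps $\iota\alpha|_\fv$, with $\alpha\in H^1(M;\fv)$ rational, form a left ideal in the semisimple algebra of flat rational endomorphisms of $\fv$. We have just seen that this ideal annihilates no irreducible subsystem. So it contains the identity.

For the corresponding $\alpha$, restriction to a fiber is a homomorphism $\Gamma\to\fv$. It extends uniquely to a Lie algebra homomorphism $\lambda:\fn\to\fv$. This is flat because $\alpha$ is globally defined, and $\lambda|_\fs=\iota\alpha$.
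\end{proof}

\begin{claim}\label{ham}
The monodromy of $\fh$ is finite.
\end{claim}

\begin{proof}
Otherwise, since the monodromy is integral, it is unbounded on some fixed real irreducible summand $E\subset\fh$. Let $H$ be the harmonic metric on $E$ given by proposition \ref{hodge}. Its average energy is at most that of $h$, hence bounded. The Bochner formula for harmonic maps and the mean value inequality bound $\Psi$ pointwise, and elliptic estimates bound all its derivatives. By lemma \ref{rep}(2), we may scale $H$ to be uniformly equivalent to $h$.

The section $\mu$, restricted to $E$, is bounded. Indeed $d\mu$ is bounded, so $\mu(x)$ is moved a bounded distance by each generator of $\Pi$, and $E^*$ has no nonzero invariant vector.

Consider the semipositive quadratic form $\beta(v)=\tr(\Psi(Jv)^2)$ on $E$. In any local limit $H$ is invariant under $v\in E$, so $\Psi(v)=0$ and $\Psi^{1,0}(v^{1,0})=-\frac{\sqrt{-1}}2\Psi(Jv)$. By proposition \ref{hodge}(1), $\beta(v)$ is then a real-valued holomorphic function, hence constant. Thus $d\beta\to0$ uniformly on $M_i$.

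Scale the inner products $H(x_i)$ so that they converge on the fixed space $E$, as lemma \ref{rep}(2) allows. With the same scaling, any limit of $\beta(x_i)$ is a $\Pi$-invariant semipositive form. It cannot be definite, since the monodromy is unbounded. So it vanishes by irreducibility. We conclude that
\begin{equation}\label{Jv}
\Psi(Jv)\to0\quad\text{uniformly for unit }v\in E.
\end{equation}

Let $K=H^{-1}$ be the dual metric, written in a flat frame $v_a$ of $E$. The harmonic equation reads $\operatorname{div}dK=\sum_j(\partial_jK)K^{-1}(\partial_jK)$, where $j$ runs over an orthonormal frame of $TM$. The $1$-form $\sum dK^{ab}\mu_a\mu_b$ is globally defined on $M$, and its divergence is
$$\sum_j|(\partial_jK)\mu|_H^2+2\sum_{a,b}\langle dK^{ab},d\mu_a\rangle\mu_b.$$
Since $\nabla\mu_a=\pm Jv_a+o(1)$, the second term tends to $0$ by (\ref{Jv}). Integrating gives $\fint_M|(dK)\mu|^2\to0$. By the derivative bounds and volume comparison, $(dK)\mu\to0$ uniformly.

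In any local limit we therefore have $(dK)\mu=0$, and $K$ is invariant under each $Jv$. Taking the Lie derivative along $Jv$ shows that $dK$ annihilates the covectors $g(v,\cdot)|_E\in E^*$. These span $E^*$ wherever $E\to T_x$ is injective.

That happens on a dense set. For commuting Killing fields, the isotropy algebra at a point near $x$ is contained in the one at $x$, by nearest point projection to the local orbit of $x$. On the open dense set where its dimension is locally constant, it is thus locally constant. It is then zero, because a Killing field that vanishes on an open set vanishes identically.

Hence $dK=0$ in every local limit, and $\Psi\to0$ uniformly. The limit of the scaled inner products $H(x_i)$ is then $\Pi$-invariant. This contradicts the unboundedness of the monodromy.
\end{proof}

On a finite cover of $M$, the torus $\fh/\fh_\Z$ now acts with moment map $\mu$. Take $v\in\fh$ generating a dense subgroup. A maximum point of $\mu(v)$ is fixed by the whole torus. Thus $\fh\subset\fz_x$ for some $x\in M$. Since $\lambda(v)=\alpha(v)$ for $v\in\fs$, (\ref{iso}) gives
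\begin{equation}\label{long}
\lambda|_\fh=0,\qquad|v|\geq c>0\quad\text{for all }0\neq v\in\fh_\Z.
\end{equation}
By lemma \ref{rep}(2), there is also a flat projection $\mathsf p:\fs\to\fh$ of bounded norm.

\begin{claim}\label{abel}
$\fn=\fs$.
\end{claim}

\begin{proof}
Suppose not. Measure lengths in $\fn$ at a point over $q_0$. The Lie bracket is bounded, by proposition \ref{cfg}(3). The group $\Gamma$ is generated by elements $\gamma$ with $|\log\gamma|\leq C\delta$. An iterated commutator of them gives a nonzero lattice vector of length at most $C\delta$ in the center $\bar\fz$ of $\fn/\fs$. Note that $\bar\fz$ is a local system on $Q$, and that its quotient norm is $C$-bounded.

Take a shortest nonzero lattice vector in $\bar\fz$, of length $\epsilon\leq C\delta$. Let $V$ be the span of its $\Pi$-orbit and $V_\Z$ the lattice in $V$. Translates of this vector by words of bounded length span $V$. So all successive minima of $V_\Z$ lie between $\epsilon$ and $C\epsilon$. In a reduced basis, the monodromy of the generators is given by bounded integer matrices. We may therefore assume that $V_\Z$ is a fixed $\Pi$-lattice whose basis vectors have length $O(\epsilon)$.

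Let $\widetilde V\subset\fn$ be the preimage of $V$. Then $[\fn,\widetilde V]\subset\fs\cap\ker\lambda=\fh$. Let $\gamma$ be one of the short generators, and let $\exp\tilde v\in\Gamma$ lift a basis vector of $V_\Z$. Their commutator is $\exp[\log\gamma,\tilde v]$, so $[\log\gamma,\tilde v]\in\fh_\Z$. This bracket depends only on $\tilde v$ modulo $\fs$, so its length is $O(\delta\epsilon)$. By (\ref{long}) it vanishes. Hence $\widetilde V\subset\fz$, and we obtain an extension of $\Pi$-lattices
$$0\to\fs_\Z\to\widetilde V_\Z\to V_\Z\to0,$$
with class $\xi\in H^1(\Pi;\Hom(V_\Z,\fs_\Z))$.

The map $\lambda$ splits this extension modulo $\fh$. So the image of $\xi$ in the fixed group $H^1(\Pi;\Hom(V_\Z,\fu_\Z))$ is torsion. Thus, for a fixed integer $k\geq1$, $k\xi$ is the image of some $\xi'\in H^1(\Pi;\Hom(V_\Z,\fh_\Z))$.

Let $s:V\to\widetilde V$ be the orthogonal section at $q_0$. Over $\mathbb R$, the class $\xi'$ is represented by the cocycle
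$$\sigma\mapsto k\,\mathsf p\circ(\sigma s\sigma^{-1}-s).$$
For fixed $\sigma\in\Pi$, its value on a fixed vector of $V_\Z$ has length $O(\epsilon)$. Let $\Pi'$ be the kernel of the monodromy of $\fh$, a fixed subgroup of finite index. Pairing $\xi'$ with fixed generators of $H_1(\Pi';V_\Z)$ gives vectors of $\fh_\Z$ of length $O(\epsilon)$. These vanish by (\ref{long}). So $\xi'$ is rationally zero on $\Pi'$, and hence on $\Pi$.

The extension therefore splits over $\mathbb Q$. This produces a nonzero rational subsystem of $\fz$ meeting $\fs$ trivially, which contradicts the definition of $\fs$.
\end{proof}

\begin{proof}[Proof of proposition \ref{bdd}]
By claim \ref{abel}, $P\to Q$ is a $G$-equivariant torsor under the bundle of tori $\fs/\fs_\Z$. Such torsors are classified by their Euler classes $e\in H^2_G(Q;\fs_\Z)$. This follows from the exponential sequence, because the sheaf of smooth sections of a $G$-vector bundle has no higher equivariant cohomology when $G$ is compact \cite{Cr}. We show that $\fs_\Z$ and $e$ can be taken to be fixed.

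At the common zero $x$ of $\fh$ we have $\fh\subset\fz_x\subset\ker\lambda=\fh$. By (\ref{iso}), we can identify $\fh_\Z$ with a fixed $\Pi$-lattice in such a way that $h$ is uniformly equivalent to a fixed metric. By semisimplicity, the class of $0\to\fh_\Z\to\fs_\Z\to\fu_\Z\to0$ is a torsion element of a fixed finitely generated group. So we may assume that this whole sequence is fixed.

The Borel construction of $P$ is homotopy equivalent to $M$, and it is a torus bundle over the Borel construction of $Q$. In its Leray spectral sequence, $d_2\lambda=\pm\lambda_*e$. Since $\lambda$ is the restriction of the global class $\alpha$, we get $\lambda_*e=0$. Hence the real class $e_{\mathbb R}$ lies in the summand $H^2_G(Q;\fh)$, and $e_{\mathbb R}=\mathsf p_*e_{\mathbb R}$.

Let $\theta$ be the connection form given by orthogonal projection to the fibers. In the Cartan model, $e_{\mathbb R}$ is represented by $\zeta\mapsto d\theta-\theta(\zeta_P)$, where $\zeta_P$ is the field generated by $\zeta\in\operatorname{Lie}G$. For horizontal $X,Y$ and $v\in\fs$ we have $|\langle d\theta(X,Y),v\rangle|=2|\langle\nabla_Xv,Y\rangle|$. So both terms are bounded with respect to $h$, by proposition \ref{cfg}.

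Applying $\mathsf p$, we find that $e_{\mathbb R}$ is bounded in the fixed finite dimensional space $H^2_G(Q;\fh)$. The integral class $e$ therefore takes finitely many values. Along a subsequence the $P_i$ are equivariantly diffeomorphic, and the $M_i=P_i/G$ are diffeomorphic.

If $\vol M_i\to0$, then $\fn\neq0$, and $\Gamma$ has a nonzero element of length $O(\delta)$. By (\ref{long}), $\fn\neq\fh$, so $\fv\neq0$. The image of $\Gamma$ in $\pi_1(M)$ is abelian and normal. It is infinite because $\alpha$ restricts to a nonzero homomorphism from it to $\fv$.
\end{proof}

\section{\bf Proof of theorem \ref{thm2}}

We have $S\geq-2n^2$ and $\vol B(x,1)\geq c(n,D)\vol M$. Hence $\fint_{B(x,1)}S\leq C(n,D,\Lambda)$ for every $x$, and theorem \ref{thm3} applies. By Shi's estimates \cite{Shi}, $g(\tau)$ satisfies $|\nabla^k\Rm|\leq C_k$. By (\ref{basic}), its diameter is at most $2D$ and its volume is at most $C\vol(g_0)$.

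If (1) or (2) failed, we would obtain a sequence contradicting proposition \ref{bdd}.

For (3), the bound $|\Rm|\leq A/t$ and (\ref{dist}) give
$$d_\tau\geq(t/\tau)^Cd_t\geq(t/\tau)^C(d_0-C\sqrt t).$$
For a given pair of points take $t=cd_0^2$, with $c$ small. This yields $c'd_0^{C'}\leq d_\tau\leq2d_0$ with uniform constants. So any limit of the metrics $g_0$ is bi-H\"older homeomorphic to a limit of the metrics $g(\tau)$. The latter is $Q/G$, by proposition \ref{cfg}. We saw in section 4 that the groups $G_q^0$ are tori. \qed

\section{\bf Proof of the main theorem}

It remains to understand small rational curves. The argument below adapts the one known for manifolds with nef tangent bundle \cite{DPS,SW}.

\begin{prop}\label{fano}
Let $M^n$ be compact K\"ahler with $BK\geq-1$. Suppose that it contains a rational curve of area less than $\pi$. Then there is a holomorphic submersion $M\to Y$ whose fibers are Fano manifolds of positive dimension, covered by such curves.
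\end{prop}

\begin{proof}
Let $f:\mathbb P^1\to M$ have area less than $\pi$. Each summand $\mathcal O(k)$ of $f^*TM$ is a quotient bundle, so its curvature form is at least $-2f^*\omega$. Thus $k>-1$, and $f$ is free.

By Gromov compactness, there are rational curves of least area, and their moduli space is compact. They are birational onto their images. Let $\mathcal H$ be a connected component of this space. Since the curves are free, $\mathcal H$ is smooth, and the universal $\mathbb P^1$-bundle $\mathcal U\to\mathcal H$ maps submersively onto $M$.

Let $Z_k$ be the space of chains of $k$ curves from $\mathcal H$, that is, the $k$-fold fiber product of $\mathcal U\times_{\mathcal H}\mathcal U$ over $M$. Put $Z_0=M$. Each $Z_k$ is a compact manifold, and its two endpoint maps $e,e':Z_k\to M$ are submersions. Each component of $Z_{k+1}$ lies over a component of $Z_k$. Its image under $(e,e')$ contains the image of the latter, because the last step of a chain can be made trivial.

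Choose a component $Z$ of some $Z_k$ whose image $R\subset M\times M$ has the largest possible dimension, say $n+d$. Then $d\geq1$. These images are irreducible, so appending a step does not enlarge $R$. Also $R$ contains the diagonal. Hence $R$ is the equivalence relation generated by the curves of $\mathcal H$.

Each class $R_x$ has dimension at least $d$ at every point, being a fiber of $R\to M$. The rank of $e'$ on $Z\cap e^{-1}(x)$ is at most $d$. So $R_x$ has pure dimension $d$, and this rank equals $d$ at some point $z$. Near $z$ the map $(e,e')$ has constant rank. Its image is a smooth germ $B\subset R$ of dimension $n+d$, on which both projections are submersions.

Take a germ $\Sigma$ of dimension $n-d$ through $e'(z)$, transverse to $B_x$. Then $B\cap(M\times\Sigma)$ is the graph of a submersion $\phi$ from a neighborhood of $x$ to $\Sigma$, with $\phi(y)\in R_y$. Every class meets this neighborhood in a union of level sets of $\phi$. By dimension, the corresponding set of values is discrete. The classes are therefore the leaves of a regular holomorphic foliation.

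Each leaf $F$ is compact K\"ahler and rationally chain connected. Hence it is projective and simply connected \cite{Ca1,Ca2}. By Reeb stability, the leaves are the fibers of a holomorphic submersion.

The curves of $\mathcal H$ in $F$ span $N_1(F)$ \cite[IV.3.13.3]{Ko}, and they are all homologous in $M$. The bundle $-K_F=-K_M|_F$ has positive degree on them, since they are free. So there is $c>0$ with $-K_F\cdot C=c\int_C\omega$ for every curve $C\subset F$. By Kleiman's criterion, $F$ is Fano.
\end{proof}

\begin{proof}[Proof of theorem \ref{thm1}]
Suppose first that $M$ contains a rational curve of area less than $\pi$, and apply proposition \ref{fano}. If $\dim Y>0$, we are in case (b). If $Y$ is a point, $M$ is Fano, and Fano $n$-folds form finitely many deformation families \cite{KMM}.

Now suppose that every rational curve has area at least $\pi$. By proposition \ref{cone}, the class $[\omega]-\frac\pi{2n}c_1(M)$ is nonnegative on every positive closed current of bidimension $(1,1)$. Pairing it with $\omega^{n-1}$ gives
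$$\fint_MS=2\pi n\,\frac{c_1(M)\cdot[\omega]^{n-1}}{[\omega]^n}\leq4n^2.$$
By theorem \ref{thm2} with $\Lambda=4n^2$, $M$ belongs to one of finitely many diffeomorphism types, which depend only on $n$ and $D$.
\end{proof}

\end{document}
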